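# An Almost-Linear-Time Algorithm for Relative Neighborhood Graphs in Three Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper gives an algorithm that constructs the relative neighborhood graph of any $n$ points in $\mathbb R^3$ in $O(n^{1+\varepsilon})$ expected time, for every fixed $\varepsilon>0$. The best previous bounds, from 1992, were $O(n^{3/2+\varepsilon})$ for points in general position and $O(n^{7/4+\varepsilon})$ for arbitrary points. Our algorithm works in the real RAM, allows degenerate inputs, and does not depend on the spread.

We generate candidate edges as mutual nearest neighbors between well-separated sets. The lunes of these edges obey a monotonicity property, which lets us replace lune queries by ball queries with polylogarithmic overhead. We then show how to answer a batch of ball queries with arbitrary radii in almost-linear time.

## 1 Introduction

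This paper considers the construction of the *relative neighborhood graph* (RNG) of $n$ points in three dimensions. The graph joins two points unless a third point is closer to both of them than they are to each other. Toussaint [19] introduced it to describe the shape of a point set. It contains every Euclidean minimum spanning tree, and it is used in pattern recognition and clustering [10]. Its edges also determine where degree-one Vietoris–Rips homology classes are born [12].

In the plane, Supowit [18] computes the RNG in $O(n\log n)$ time. In four dimensions the graph can have quadratically many edges, for example on short arcs of two concentric orthogonal unit circles. In three dimensions, Su and Chang [17] gave a subquadratic algorithm. Agarwal and Matoušek [2] then obtained time $O(n^{3/2+\varepsilon})$ in general position and $O(n^{7/4+\varepsilon})$ for arbitrary inputs. To our knowledge these bounds have not been improved, and it has remained open whether close to linear time is possible.

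Recently, Cheng, Mo, and Ding [7] computed three-dimensional minimum spanning trees and bichromatic closest pairs in $O(n\operatorname{polylog} n)$ expected time, improving on the bound of about $n^{4/3}$ from [1]. They also bounded the number of bichromatic closest pairs by $O(n\operatorname{polylog} n)$. Two obstacles separate their result from the RNG. First, an RNG edge is certified by the emptiness of a *lune*, the intersection of two balls, and the known lune searches are more expensive than ball searches. Second, we need an answer for each of many balls with different radii, whereas a closest pair computation gives one answer for one radius. Standard range searching [14] takes about $n^{4/3}$ time even for this second task.

This paper removes both obstacles. Our candidate edges satisfy the inequality $(p'-p)\cdot(q'-q)\ge 0$ for any two candidates $pq$ and $p'q'$ between the same two sets. In three dimensions, this inequality makes a divide-and-conquer algorithm possible. At each splitting plane, a lune is either handled at once by binary search or passed to only one side.

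For the ball queries, we prove that the conflicts between points and halfspaces in $\mathbb R^4$ can be covered by dense blocks of almost-linear total size. The last step of this proof is modeled on the crossed chains and the five-pair lemma of Cheng et al. [7], which concern balls of a common radius. Our argument applies to arbitrary halfspaces and does not use their theorems.

Our contributions are the following:

- A Las Vegas algorithm for the RNG of arbitrary points in $\mathbb R^3$ with expected time $O(n^{1+\varepsilon})$.
- A reduction from searching the lunes of candidate edges to searching balls, with polylogarithmic overhead.
- As a subroutine, a deterministic $O(n^{1+\varepsilon})$-time algorithm for $n$ nearest neighbor or ball queries in $\mathbb R^3$.

Section 2 gives definitions and standard tools. Section 3 presents the RNG algorithm, and Section 4 presents the subroutine. Section 5 concludes.

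## 2 Preliminaries

### 2.1 Problem Definitions

**RNG.** Let $S$ be a set of $n$ points in $\mathbb R^3$. The *lune* of $p,q\in S$ is the intersection of the open balls of radius $|pq|$ around $p$ and $q$. Its *rim* is the circle in which the two bounding spheres meet. The pair $pq$ is an edge of the RNG if its lune contains no point of $S$.

**Envelope Queries.** A batch of *envelope queries* consists of affine functions on $\mathbb R^3$ and query points, $N$ objects in total. For each point we must return a function that is largest there. Theorem 4.10 solves this problem in $O(N^{1+\varepsilon})$ time.

The expression $r^2-|x-p|^2+|x|^2$ is affine in $x$. Hence envelope queries find nearest neighbors. They also find, for each query point, a ball containing it from a given family of open balls or of closed balls, if there is one. We call this a *ball query*.

**Model.** We use the real RAM with square roots and random choices. The notation $O^*(\cdot)$ hides a factor $n^{O(\varepsilon)}$. Table 1 lists frequently used symbols.

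| Notation | Definition |
|---|---|
| $p_i,q_i,r_i$ | Endpoints and length of candidate edge $i$. |
| $P_i,Q_i,L_i$ | Open balls of radius $r_i$ around $p_i$ and $q_i$, and $L_i=P_i\cap Q_i$. |
| $F_i(x),G_i(x)$ | $\lVert x-p_i\rVert^2-r_i^2$ and $\lVert x-q_i\rVert^2-r_i^2$. |
| $M(x,h)$ | Inner product of a row $x$ and a column $h$ (Section 4). |
| $\pi,\mu,\nu$ | A distribution on conflicts and its two marginals (Section 4). |

*Table 1: Notation.*

### 2.2 Geometric Primitives

**Cuttings.** A hyperplane *crosses* a simplex if the simplex has vertices strictly on both sides of it. Take any distribution on finitely many hyperplanes in $\mathbb R^4$ and any $R\ge1$. Every bounded set can be covered by $O(R^4)$ relatively open simplices, called *cells*, each crossed with probability at most $1/R$ [6].

**Nets.** Given $m$ affine functions on $\mathbb R^3$ and a constant $R$, we can find in deterministic $O(m)$ time a subset $\mathcal N$ of size $O(R\log R)$ with the following property [15]. Every point on the graph of $\max\mathcal N$ is strictly below at most $m/R$ of the $m$ graphs.

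**Range Trees.** After $O(n\operatorname{polylog}n)$ preprocessing, a range tree finds a point in an axis-parallel box in polylogarithmic time [3]. In the same time it finds the point other than $x$ in a translate $x+C$ of a fixed simplicial cone whose projection on the axis of $C$ is smallest [16].

### 2.3 Relevant Techniques

We will search for a range containing each point, but we need to know which ranges contain a point. Random sampling in the style of Clarkson and Shor [8] converts one task into the other.

**Lemma 2.1.** *Consider $N$ points and ranges. Suppose that, for any subsets of total size $N'$, we can find for each point a range containing it, if any, in $O^*(N')$ time. Then (a) all $k$ containments can be listed in $O^*(N+k)$ time, and (b) all nonempty ranges can be identified in $O^*(N)$ expected time.*

*Proof.* For (a), put the ranges in a balanced binary tree. Send each point down to exactly those children that have a range containing it. On each level, the searches have total size $O(N+k)$.

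For (b), order the points randomly. In phase $j=0,1,\dots$, list the containments between the first $2^j$ points and the remaining ranges, and remove the ranges found to be nonempty. For $j\geq1$, a range with $\ell$ of these points has survived the previous phase with probability at most $2^{-\ell}$. Each range therefore contributes at most one containment per phase in expectation. ∎

## 3 Relative Neighborhood Graph

We first reduce the problem to small local instances, and then give the algorithm for lunes whose rims pass near the query points. This section uses Lemma 4.9 and Theorem 4.10, whose proofs do not depend on it.

### 3.1 Generating Candidate Edges

Like earlier spanning tree algorithms [1, 5, 13], we use well-separated pairs, and as in [13] we keep their total size linear. We must also retain the points that can invalidate an edge.

**Scales.** Cover $\mathbb R^3$ by a constant number of closed simplicial cones of angular diameter at most $1^\circ$. Let $\ell_C(x)$ be the distance from $x\in S$ to the nearest other point of $S$ in $x+C$. Range trees give values $d_C(x)\in[\ell_C(x),1.01\,\ell_C(x)]$.

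By sorting, choose *scales* such that consecutive scales have ratio at least $1.5$, and every finite value $d_C(x)/1.01$ lies in $[\rho,1.5\rho)$ for some scale $\rho$. A point $x$ is *active* at $\rho$ if $d_C(x)\in[\rho/50,3\rho]$ for some $C$. Each point is active at $O(1)$ scales.

**Boxes.** Let $\delta_0$ be a small absolute constant. At scale $\rho$, greedily cover the coordinates of the active points on each axis by disjoint intervals of length $\delta_0\rho$, as in [4]. This partitions the active points into *boxes* of diameter at most $\Delta=\sqrt3\,\delta_0\rho$. Each box is within distance $2\rho$ of $O(1)$ boxes of its scale.

For two such boxes $A$ and $B$, a *candidate* is a pair $(p,q)\in A\times B$ such that $\rho\le|pq|\le2\rho$, $q$ is a nearest point of $B$ to $p$, and $p$ is a nearest point of $A$ to $q$. Ties are allowed. Any two candidates $i,j$ of $(A,B)$ satisfy

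$$|p_iq_j|\ge\max\{r_i,r_j\}.\tag{1}$$

**Lemma 3.1.** *Every RNG edge is a candidate. There are $O^*(n)$ candidates, and they can be listed in $O^*(n)$ time.*

*Proof.* Let $pq$ be an RNG edge of length $r$, and let $q\in p+C$. A point of this cone other than $p$ and closer to $p$ than $q$ would lie in the lune, so $\ell_C(p)=r$. The same holds at $q$. Thus some scale has $r\in[\rho,1.52\rho]$, and both points are active at it. A point in the box of $q$ that is closer to $p$ than $q$ would also lie in the lune, and symmetrically. So $pq$ is a candidate.

Given $(A,B)$, compute all nearest neighbor distances between the two boxes. Let $A_r$ and $B_r$ be the points for which this distance is $r$. The candidates of length $r$ are the pairs in $A_r\times B_r$ at distance at most $r$. Lemma 2.1(a) lists them using closed balls.

These pairs form a $K_{3,3}$-free graph, since three distinct spheres of radius $r$ share at most two points. For $r'$ slightly larger than $r$, they are the pairs on which the vectors $(1,p,|p|^2)$ and $(|q|^2-r'^2,-2q,1)$ have negative inner product. Apply Lemma 4.9 to these vectors. A $K_{3,3}$-free graph on $u$ vertices has $O(u^{5/3})$ edges [11], so every block of the cover has constant size. Hence there are $O^*(|A_r|+|B_r|)$ such pairs. Finally, the pairs of boxes have total size $O(n)$. ∎

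**Lemma 3.2.** *Let $pq$ be a candidate of length $r$ at scale $\rho$, and let $x\in S$ minimize $\Phi(x)=\max\{|xp|,|xq|\}$. If $0.9r\le\Phi(x)<r$, then $x$ is active at $\rho$.*

*Proof.* Assume that $\Phi(x)=|xp|$, and let $p\in x+C$. Then $d_C(x)\le2.02\rho$. It suffices to rule out a point $y\ne x$ of $S$ in $x+C$ with $|xy|\le r/50$.

Such a point has $|yp|<|xp|$. If $|xq|\le0.86r$, then $|yq|\le0.88r<\Phi(x)$. Otherwise the law of cosines gives $\cos\angle pxq>0.27$. Then $\angle yxq<76^\circ$, and so $|yq|<|xq|$. In both cases $\Phi(y)<\Phi(x)$, a contradiction. ∎

### 3.2 Searching Near the Rim

Let $J$ be a set of candidates satisfying (1), and let $X$ be a set of points. Suppose that, for a small absolute constant $\delta$:

- every $p_i$ is within $\delta$ of $(0,0,-\tfrac12)$;
- every $q_i$ is within $\delta$ of $(0,0,\tfrac12)$;
- every point of $X$ is within $\delta$ of $o=(\tfrac{\sqrt3}2,0,0)$.

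We want to find, for each point of $X$, a lune containing it if there is one.

We split $X$ by a plane $x_2=\tau$ with $|\tau|\le\delta$. Let $z_i$ be the point near $o$ where the rim of $L_i$ meets this plane. Fix a ball $Z$ of radius $O(\delta)$ around $o$ that contains $X$ and all $z_i$. For $x,z\in Z$ and $v=x-z$,

$$\begin{aligned}F_i(x)-F_i(z)&=\sqrt3\,v_1+v_3+O(\delta|v|),\\ G_i(x)-G_i(z)&=\sqrt3\,v_1-v_3+O(\delta|v|).\end{aligned}\tag{2}$$

Call a nonzero vector $v$ *lateral* if $|v_1|,|v_3|\le|v_2|/10$. Call it *radial* if $|v_1|\ge\max\{|v_3|,|v_2|/10\}$. The inner product of two lateral vectors has the sign of the product of their second coordinates. If $v$ is radial, both differences in (2) have the sign of $v_1$.

For $x\in Z$, candidate $i$ is *low* if $(z_i)_3\le x_3-|x_2-\tau|/20$, *high* if $(z_i)_3\ge x_3+|x_2-\tau|/20$, and *level* if it is neither.

**Lemma 3.3.** *If $i$ is low for $x$, then $x\in P_i$ implies $x\in L_i$. If $i$ is high, then $x\in Q_i$ implies $x\in L_i$. If $i$ is level, then $x-z_i$ is lateral or radial.*

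*Proof.* Let $v=x-z_i$, and recall that $F_i(z_i)=G_i(z_i)=0$. Suppose that $i$ is low. If $v$ is zero or radial, then $F_i(x)$ and $G_i(x)$ have the same sign. Otherwise $v_3>0$ and $|v|=O(v_3)$, so (2) gives $G_i(x)<F_i(x)$. The high case is symmetric. In the level case $|v_3|<|v_2|/20$, and the claim follows by comparing $|v_1|$ with $|v_2|/10$. ∎

The next lemma is where we use mutual nearest neighbors.

**Lemma 3.4.** *Let $u=p_j-p_i$ and $w=q_j-q_i$. Then $u\cdot w\ge0$. If $F_j-F_i$ has a zero in $Z$ and is not identically zero, then $u$ is lateral. The same holds for $G_j-G_i$ and $w$.*

*Proof.* The function $H=F_j-F_i$ is affine with gradient $-2u$. By (1), $H(q_i)\ge0\ge H(q_j)$, so $H$ vanishes at some $q^*$ on the segment $q_iq_j$. Also by (1),

$$2u\cdot w=H(q_i)-H(q_j)=|p_jq_i|^2+|p_iq_j|^2-r_i^2-r_j^2\ge|r_i^2-r_j^2|.$$

Hence $H(p_i)=|u|^2+r_i^2-r_j^2=O(\delta|u|)$. Thus $u\cdot(q^*-p_i)=O(\delta|u|)$, which gives $u_3=O(\delta|u|)$.

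If $H(x)=0$ for some $x\in Z$, then $u\cdot(x-q^*)=0$, which gives $u_1=O(\delta|u|)$. If moreover $H\not\equiv0$, then $u\ne0$, so $u$ is lateral. The claim for $w$ is symmetric. ∎

Call $i$ *covered* if $z_i\in L_j$ for some $j\in J$, and *exposed* otherwise. We show that a covered lune can be dropped on one side of the plane, and that the exposed lunes can be binary searched.

**Lemma 3.5.** *If $z_i\in L_j$, then $(z_i)_1<(z_j)_1$. Moreover, we can compute in constant time a sign $\sigma$ with the following property. If $x\in L_i\cap Z$, $\sigma(x_2-\tau)>0$, and $i$ is level for $x$, then $x\in L_j$.*

*Proof.* The first claim follows from (2), because $z_i-z_j$ has second coordinate zero and $F_j(z_i),G_j(z_i)<0$.

Choose $\sigma$ to be the sign of $u_2$ if $u$ is lateral, and the sign of $w_2$ if $w$ is lateral. These rules agree because $u\cdot w\ge0$. If neither applies, choose $\sigma$ arbitrarily.

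Let $v=x-z_i$. If $v$ is radial, then $x\in L_i$ forces $v_1<0$. So $F_j(x)<F_j(z_i)<0$, and likewise $G_j(x)<0$.

Now let $v$ be lateral. The function $H=F_j-F_i$ is negative at $z_i$. If it has no zero in $Z$, then $H(x)<0$. Otherwise $u$ is lateral, so $u\cdot v>0$, and again $H(x)=H(z_i)-2u\cdot v<0$. Thus $F_j(x)<F_i(x)<0$. The same argument gives $G_j(x)<0$. ∎

**Lemma 3.6.** *Let $i,j$ be exposed, with $(z_i)_3\le(z_j)_3$. No point of $Z$ lies in both $P_i\setminus Q_i$ and $Q_j\setminus P_j$.*

*Proof.* Candidate $i$ is low for $z_j$, and $j$ is high for $z_i$. Since both are exposed, Lemma 3.3 gives $F_i(z_j)\ge0$ and $G_j(z_i)\ge0$.

Suppose that $x$ lies in both sets. Then $i$ is not low for $x$ and $j$ is not high for $x$, so both are level. Neither $x-z_i$ nor $x-z_j$ is radial, since $x$ lies in exactly one ball of each candidate. So both vectors are lateral, and they have the same second coordinate.

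The function $F_j-F_i$ is positive at $x$ and nonpositive at $z_j$. Hence $u$ is lateral and $u\cdot(x-z_j)<0$. The function $G_j-G_i$ is negative at $x$ and nonnegative at $z_i$. Hence $w$ is lateral and $w\cdot(x-z_i)>0$. Therefore $u_2$ and $w_2$ have opposite signs, and $u\cdot w<0$. This contradicts Lemma 3.4. ∎

**Algorithm 1: RimSearch$(X,J)$**

1. If $|X|\le1$, test all lunes and return.
2. Split $X$ evenly at a median $\tau$ of the second coordinates. Sort $J$ by $(z_i)_3$.
3. For each point of $X$, and each $z_i$, search the lunes that are low or high for it.
4. For each point of $X$, search the exposed lunes.
5. Give each covered candidate to the side opposite to its sign $\sigma$ from Lemma 3.5. Recurse on both sides.

On Line 3, the low candidates form a prefix of the sorted order and the high candidates form a suffix. We split each into $O(\log n)$ nodes of a balanced tree. By Lemma 3.3, one ball query per node suffices. No candidate is level for a point on the plane, so this step also identifies the covered candidates and a covering lune for each.

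On Line 4, each point $x$ descends a balanced tree on the exposed candidates. At a node with earlier half $J_1$ and later half $J_2$, we ask for an $i\in J_1$ with $x\in P_i$. There are three cases.

- If there is none, we continue in $J_2$.
- If the answer $i$ also has $x\in Q_i$, we are done.
- Otherwise, by Lemma 3.6, $x\in Q_j$ implies $x\in L_j$ for all $j\in J_2$. One ball query settles $J_2$, and we continue in $J_1$.

A leaf is tested directly. On both lines, the queries at a tree node are answered in one batch.

**Theorem 3.7.** *Algorithm 1 finds a containing lune for every point of $X$ that has one, in $O^*(|X|+|J|)$ time.*

*Proof.* Among the lunes containing $x$, choose $L_i$ with $(z_i)_1$ largest. If $i$ is low, high, or exposed, then Line 3 or Line 4 finds a lune for $x$. Otherwise $i$ is level and covered, and $x_2\ne\tau$. By Lemma 3.5 and the choice of $i$, the point $x$ is not on side $\sigma$. So $x$ and $i$ go to the same recursive call, and correctness follows by induction.

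The recursion has $O(\log n)$ levels. On each level, every point and every candidate occurs in at most one call. The batches of ball queries therefore have total size $O((|X|+|J|)\log^2n)$. ∎

### 3.3 Overall Algorithm

**Algorithm 2: RNG$(S)$**

1. Compute the scales, boxes, and candidates.
2. For each candidate of length $r$, cover its lune by $O(1)$ axis-parallel cubes of diameter at most $r/10$. Fetch one point of $S$ from each nonempty cube. Discard the candidate if one of these points is in its lune.
3. For each pair $(A,B)$ at scale $\rho$, and each box $X$ of that scale within distance $2\rho$ of $A$, discard the candidates of $(A,B)$ whose lunes contain a point of $X$.
4. Return the remaining candidates.

To implement Line 3, fix one candidate $p^\circ q^\circ$ of length $r^\circ$ and one point $x^\circ\in X$. Suppose that $|x^\circ p^\circ|$ differs from $r^\circ$ by more than $4\Delta$. Then the statement $x\in P_i$ has the same truth value for all $x\in X$ and all candidates $i$ of $(A,B)$. So either all the lunes miss $X$, or it suffices to find the nearest neighbor in $X$ of each $q_i$. We proceed symmetrically if $|x^\circ q^\circ|$ differs from $r^\circ$ by more than $4\Delta$.

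In the remaining case, $x^\circ$ is within $4\Delta$ of both spheres of $p^\circ q^\circ$, and hence within $O(\Delta)$ of their rim. A similarity puts the instance in the form of Section 3.2, with $\delta=O(\delta_0)$. We then apply Theorem 3.7 and Lemma 2.1(b).

**Theorem 3.8.** *For every fixed $\varepsilon>0$, a Las Vegas algorithm computes the relative neighborhood graph of any $n$ points in $\mathbb R^3$ in $O(n^{1+\varepsilon})$ expected time.*

*Proof.* Every RNG edge is a candidate by Lemma 3.1, and it is never discarded. Consider a candidate of length $r$ with a nonempty lune, and let $x$ be as in Lemma 3.2. If $\Phi(x)<0.9r$, the point fetched from the cube of $x$ lies in the lune, so Line 2 discards the candidate. Otherwise $x$ is active, and Line 3 discards it.

Each box and each candidate takes part in $O(1)$ instances on Line 3. The total expected time is thus $O^*(n)$. Rescaling $\varepsilon$ gives the theorem. ∎

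## 4 Batched Envelope Queries

A *row* is a vector $x=(1,x_2,\dots,x_5)$ and a *column* is a vector $h=(h_1,\dots,h_4,1)$. We work with finite families, in which vectors may repeat. A row and a column *conflict* if $M(x,h)=\langle x,h\rangle<0$. Equivalently, the point $(x_2,\dots,x_5)\in\mathbb R^4$ lies strictly below the hyperplane described by $h$. Reversing the order of the coordinates exchanges the roles of rows and columns.

We show that a sparse conflict graph cannot contain an expanding subgraph. In such a subgraph, we would be able to put both the rows and the columns in convex position (Section 4.2). We would then find a small forest whose signs are inconsistent (Section 4.3). Section 4.4 turns this fact into an algorithm.

### 4.1 Expanding Systems

A *$(\theta,C,\gamma)$-system* is a probability distribution $\pi$ on conflicts, with positive marginals $\mu$ and $\nu$, such that

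$$\pi(A\times B)\le C\big(\mu(A)\nu(B)\big)^\theta\quad\text{for all sets }A,B,\tag{3}$$

and the set of all conflicts has $\mu\times\nu$ measure at most $\gamma$. An exponent $\theta\in(0,1)$ is *feasible* if, for some $C$, such systems exist for all $\gamma>0$. Our goal is to show that no $\theta>1/2$ is feasible.

**Lemma 4.1.** *Let $\mu_0,\nu_0$ have mass at most $1$, and let the conflicts have $\mu_0\times\nu_0$ measure at most $\gamma$. Let $\pi_0$ be a measure on conflicts with mass in $[c,1]$ and marginals at most $\Lambda\mu_0$ and $\Lambda\nu_0$. If $\pi_0(A\times B)\le C(\mu_0(A)\nu_0(B))^\theta$ for all $A,B$, then a $(\theta,C',C'\gamma)$-system exists, where $C'$ depends only on $c,C,\Lambda$.*

*Proof.* Repeatedly delete a row or column whose current marginal is at most $c/4$ times its $\mu_0$ or $\nu_0$ measure. This removes mass at most $c/2$. After normalization, the remaining marginals are within constant factors of $\mu_0$ and $\nu_0$. ∎

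**Lemma 4.2.** *Every feasible $\theta$ is at most $4/5$.*

*Proof.* Take a system with $\gamma\le1/(2R)$ and a cutting for $\nu$ with parameter $R$. Assign each row to a cell containing it. A column in conflict with a row of a cell either crosses the cell or lies strictly above all of it.

The cells for which columns of the second kind have measure more than $1/R$ have total $\mu$-measure at most $\gamma R\le1/2$. Summing (3) over the other cells and using concavity gives $1/2\le O(R^{4(1-\theta)-\theta})$. Now let $R\to\infty$. ∎

**Random Forests.** Consider a fixed forest whose edges join *row nodes* to *column nodes*. Label a root in each tree independently according to $\mu$ or $\nu$. Label each child according to $\pi$, conditioned on the label of its parent. The resulting distribution does not depend on the choice of roots, and every edge has distribution $\pi$. For $\theta\in(1/2,1)$, let

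$$\theta^+=\theta+(2\theta-1)(1-\theta)/\theta\in(\theta,1).$$

**Lemma 4.3.** *Two distinct nodes receive labels in given sets of measures $\alpha$ and $\beta$ with probability $O((\alpha\beta)^\theta)$. The probability is $O((\alpha\beta)^{\theta^+})$ if the nodes are at distance at least three or in different trees.*

*Proof.* Nodes in different trees are independent. For the other cases, let $A$ have measure $\alpha>0$. For a label $u$, let $f(u)$ be the probability that a random neighbor of $u$ lies in $A$. Let $q(\lambda)$ be the measure of $\{f>\lambda\}$.

We have $\lambda q(\lambda)\le\alpha$, and (3) gives $\lambda q(\lambda)\le C(\alpha q(\lambda))^\theta$. Using the first bound for $\lambda\le\alpha^{(2\theta-1)/\theta}$ and the second for larger $\lambda$, we get

$$\int_0^\infty q(\lambda)^\theta\,d\lambda=O(\alpha^{\theta^+}).$$

Since $f=\int_0^\infty\mathbf 1[f>\lambda]\,d\lambda$, extending a path by one edge turns exponent $\theta$ at that end into $\theta^+$. Start from (3), extend once at each end, and continue by induction. ∎

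**An Extremal Sequence.** Suppose for contradiction that the supremum $\theta^*$ of the feasible exponents exceeds $1/2$. By Lemma 4.2 and continuity, there is a feasible $\theta>1/2$ with $\theta^+>\theta^*$. Fix a sequence of $(\theta,C,\gamma)$-systems with a common $C$ and with $\gamma\to0$. Through Section 4.3, the symbols $o(1)$ and $\Omega(1)$ refer to this sequence, and we pass to subsequences freely.

Raising the rows slightly and then perturbing all vectors preserves the conflicts. So we may assume that $M$ is never zero, and that any five rows, or any five columns, are linearly independent. Each row or column has measure at most $\sqrt\gamma=o(1)$, because its neighbors have at least its own measure. The following facts hold in every fixed forest.

**(F1)** *A row node and a column node that are not adjacent have $M>0$ with probability $1-o(1)$.*

Otherwise, restrict their joint distribution to conflicts. Lemmas 4.3 and 4.1 would make $\theta^+$ feasible.

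**(F2)** *Given disjoint sets of rows, each of measure at most $\xi$, two distinct row nodes land in the same set with probability $O(\xi^{2\theta-1})$. The same holds for columns.*

This follows by summing the bound of Lemma 4.3 over the sets.

**(F3)** *There is a constant $R$ such that, for a cutting with parameter $R$, the following has probability at least $0.99$. On a path $x'-h-x-h'$, the column $h'$ conflicts with no vertex of the cell of $x'$.*

Otherwise, for each $R$ there is a system with $\gamma\le1/R$ in which this fails. List the vertices of every cell in five positions, with repetitions if needed. For one position, the vertex of the cell of $x'$ conflicts with $h'$ with probability at least $0.002$. Replace each row by this vertex. An independent column conflicts with the new row only if it crosses the cell or conflicts with the old row. This has probability at most $2/R$. Again Lemmas 4.3 and 4.1 would make $\theta^+$ feasible.

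### 4.2 Convex Frames

A pair $(X',H')$ of sets of rows and columns is *large* if $\pi(X'\times H')=\Omega(1)$. A *frame* for it consists of dual bases of $\mathbb R^5$ and a positive rescaling of each vector, after which

$$x=(1,t,a,a_1,a_0),\qquad h=(c_0,c_1,b,s,1),$$

and hence

$$M(x,h)=c_0+tc_1+ab+a_1s+a_0.\tag{4}$$

Frames do not change the signs of $M$. At most four rows share a value of $t$. So for any constant $K$, we can cut $X'$ into at most $K$ *intervals* of the $t$-order, each of measure at most $2/K$. The same holds for columns and $s$.

The rows are *convex* in a frame if the following holds with probability $1-o(1)$ in every fixed forest. In the $(t,a)$-plane, each row node labeled in $X'$ lies on a nonvertical line that has all other such nodes strictly above it. Convexity of the columns is defined in the $(s,b)$-plane.

A point $(s_0,b_0)$ is a *center* if the following has probability $\Omega(1)$ for a row node with four leaves. The labels lie in $X'$ and $H'$, and the point is interior to the convex hull of the leaves in the $(s,b)$-plane. Centers in the $(t,a)$-plane are defined symmetrically.

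**Lemma 4.4.** *If there is a center $(s_0,b_0)$, then some large pair contained in $(X',H')$ has a frame in which the rows are convex. If the columns were convex, they remain convex.*

*Proof.* Keep the rows of $X'$ for which the defining event has at least half of its overall probability. They have measure $\Omega(1)$. Keep the columns of $H'$ with $b<b_0$. One of the four leaves is such a column, so the new pair is large.

Put $\varphi=ab_0+a_1s_0+a_0$. By (4), we obtain a frame by writing

$$x=(1,t,\varphi,a_1,-a),\qquad h=\frac{(c_0,\,c_1,\,1,\,s-s_0,\,b_0-b)}{b_0-b}.$$

Given a forest, attach four new leaves to every row node. Conditioned on any original labels, with probability $\Omega(1)$ every node labeled with a kept row has leaves that surround the center. A convex combination of these leaves has $(s,b)=(s_0,b_0)$, so it defines a function $\bar c_0+t\bar c_1+\varphi$ on rows. By (F1), with probability $1-o(1)$ this function is negative at that row node and positive at all others. Since the conditional probability was $\Omega(1)$, the rows are convex in the $(t,\varphi)$-plane.

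Now suppose that the columns were convex. Add an independent star, which with probability $\Omega(1)$ surrounds the center. As before, with probability $1-o(1)$ each kept column node has an affine function $\lambda=b-ms-m'$ that vanishes on it and is positive at the other kept column nodes and at the center. In the new coordinates $\tilde s=(s-s_0)/(b_0-b)$ and $\tilde b=1/(b_0-b)$,

$$\frac{\lambda}{b_0-b}=\lambda(s_0,b_0)\,\tilde b-m\tilde s-1.$$

The coefficient of $\tilde b$ is positive, so the columns remain convex. ∎

**Lemma 4.5.** *Some large pair has a frame in which both the rows and the columns are convex.*

*Proof.* We find a center twice. Start with the original coordinates. Consider a row node $x$ with leaves $h_1,h_2,h_3$, and let $x'$ be a further neighbor of $h_2$. The leaves have increasing $s$-coordinates with probability $1/6-o(1)$, by symmetry and (F2).

The column $h_2$ conflicts with some vertex of the cell of $x'$. By (F3), with probability at least $0.98$ neither $h_1$ nor $h_3$ does. There are $O(1)$ vertices, and at most four columns vanish at each. So there is a fixed vertex $v$ such that, with probability $\Omega(1)$, the leaves are in increasing order and $\langle v,\cdot\rangle$ has signs $+,-,+$ on them.

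Use the basis $(\pm e_2,e_3,v,e_4,e_5)$ for the rows. In the dual basis, $s$ is unchanged and $b=\langle v,h\rangle$. At most four rows have first coordinate zero. Choose the sign so that the rows with positive first coordinate carry probability $\Omega(1)$ of the event above. Rescaling these rows gives a frame.

By the Cauchy–Schwarz inequality, the event holds for two independent middle leaves simultaneously with probability $\Omega(1)$. By (F2), for a large constant $K$ they lie in different intervals with probability $\Omega(1)$. So some fixed $s_0$ separates them with probability $\Omega(1)$. The four leaves then occupy the four open quadrants around $(s_0,0)$, which is therefore a center. Lemma 4.4 makes the rows convex on a large pair $(X',H')$.

Next, consider a column node with eight leaves. By Jensen's inequality, all labels lie in $H'$ and $X'$ with probability $\Omega(1)$. By (F2) and the pigeonhole principle, we may also require the leaves to lie in eight fixed intervals $I_1<\dots<I_8$.

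Keep the leaves in the even intervals, and add four isolated row nodes in the odd intervals. With probability $\Omega(1)$, the eight rows form a convex octagon in the $(t,a)$-plane. The two diagonals through the odd vertices define four sectors, each containing one leaf. So their crossing point is interior to the hull of the leaves. Fixing the labels of the isolated nodes by averaging gives a center in the $(t,a)$-plane. Apply Lemma 4.4 with rows and columns exchanged. ∎

### 4.3 A Forbidden Forest

Fix the large pair $(X',H')$ and the frame of Lemma 4.5. Let $\mathcal F$ be the forest with row nodes $x,z,y^-,y,y^+$, column nodes $h,k,g^-,g,g^+$, and the eight edges

$$xh,\quad xg,\quad yh,\quad y^-g,\quad y^+g,\quad yg^-,\quad yg^+,\quad zk.$$

It contains a zigzag of five pairs like the one in [7]. A labeling is *ordered* if $t$ is strictly monotone along $x,z,y^-,y,y^+$ and $s$ is strictly monotone along $h,k,g^-,g,g^+$.

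In the $(t,a)$-plane, let $\mathsf{rise}_a$ be the height of $y$ above the line $xz$. Let $\mathsf{sag}_a$ be the depth of $y$ below the chord $y^-y^+$. Define $\mathsf{rise}_b$ and $\mathsf{sag}_b$ in the same way for $g$, the line $hk$, and the chord $g^-g^+$.

**Lemma 4.6.** *If a labeling is ordered and $M>0$ on all nonadjacent pairs, then $\mathsf{rise}_a\,\mathsf{rise}_b<\mathsf{sag}_a\,\mathsf{sag}_b$.*

*Proof.* Give three rows in monotone order the weights $(\alpha,-1,\alpha')$, where $\alpha,\alpha'>0$ are chosen to annihilate affine functions of $t$. Weight three columns likewise by $(\beta,-1,\beta')$. In the weighted sum of the nine entries of $M$, only the term $ab$ of (4) survives. The sum is therefore the product of the depths of the middle row and the middle column below their chords.

For the rows $x,z,y$ and columns $h,k,g$, this product is $\alpha'\beta'\,\mathsf{rise}_a\,\mathsf{rise}_b$. The entries $xh,xg,yh,zk$ are negative and have positive weight. The entries $xk,yk,zh,zg$ are positive and have negative weight. Hence $\mathsf{rise}_a\,\mathsf{rise}_b<M(y,g)$.

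For the rows $y^-,y,y^+$ and columns $g^-,g,g^+$, the product is $\mathsf{sag}_a\,\mathsf{sag}_b$. The four corner entries are positive and have positive weight. The four entries next to the middle one are negative and have negative weight. Hence $M(y,g)<\mathsf{sag}_a\,\mathsf{sag}_b$. ∎

To violate this inequality, we need freedom in placing the forest. Given ten ordered intervals, the *forward* placement puts the five row nodes, or the five column nodes, in intervals $1,2,6,7,8$, in the order listed above. The *backward* placement uses intervals $10,9,5,4,3$.

**Lemma 4.7.** *There are intervals $J_1<\dots<J_{10}$ of a subset of $H'$ with the following property. For each column placement, there are intervals $I_1<\dots<I_{10}$ of $X'$ such that, with either row placement, a random labeling of $\mathcal F$ follows both placements with probability $\Omega(1)$.*

*Proof.* Let $\pi(X'\times H')\ge p_0>0$ and $\kappa=(2\theta-1)/3$. We write $\pi(\cdot\mid h)$ and $\pi(\cdot\mid x)$ for the distribution of a random neighbor.

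*Step 1: columns with common row intervals.* Cut $X'$ into intervals using a large constant $K$, chosen in Step 3. Call an interval $I$ *typical* for $h$ if

$$K^{-2}\le\pi(I\mid h)\le K^{-\kappa}.$$

The pairs $(x,h)$ for which the interval of $x$ violates the lower bound have mass at most $1/K$. Those violating the upper bound have mass $O(K^{\kappa}K^{-3\kappa})$, by (F2) for two neighbors of $h$. So, for large $K$, columns of $H'$ of measure at least $p_0/4$ give probability at least $p_0/4$ to their typical intervals.

Among these columns, choose a set $H''$ of measure $\Omega(1)$ whose members all have the same typical intervals. Let $X''$ be the union of these intervals. Let $\pi''$ be $\pi$ conditioned on $X''\times H''$. Then $\pi''\le\Lambda\pi$ for a constant $\Lambda$ depending on $K$.

*Step 2: rows with common column intervals.* Fix an integer $D\ge48/\kappa$ and a large constant multiple $m$ of $D$. Cut $H''$ into at most $2^m$ intervals of $\nu$-measure at most $2^{1-m}$. Name them in order by $m$-bit strings, and let $V$ be the name of the interval containing $h$.

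If $\pi''(V\mid x)>2^{-\kappa m}$, then either $\pi''(x)<2^{-\kappa m}\mu(x)$ or $\pi(V\mid x)>2^{-2\kappa m}/\Lambda$. By (F2), these events have total $\pi''$-probability $O(\Lambda^22^{-\kappa m})$. This is at most $1/2$ for large $m$. So under $\pi''$, the entropy of $V$ given $x$ is at least $\kappa m/2$ bits.

By the chain rule, some block of $D$ bits has entropy at least $\kappa D/2$ given $x$ and the preceding bits. Prefixes of probability below $\kappa2^{-m}/4$ contribute at most $\kappa D/4$ to this entropy. Hence there is a prefix $W$ of probability $\Omega(1)$ for which the next $D$ bits have entropy at least $\kappa D/4$ given $x$. Let $\pi^W$ be $\pi''$ conditioned on $W$. These $D$ bits divide $W$ into at most $2^D$ intervals.

With $\pi^W$-probability at least $\kappa/8$, the entropy given the particular row $x$ is at least $\kappa D/8\ge6$. Such a row gives probability at least $\zeta=1/(D2^D)$ to ten of the intervals. Otherwise its entropy would be at most $1+\log_29+1<6$. So there are fixed intervals $J_1<\dots<J_{10}$ that work for rows of $\pi^W$-probability at least $p_1=\kappa2^{-10D}/8$.

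From these rows, discard those with $\pi^W(x)<p_1\mu(x)/2$. Call the remaining set $Y$. Then $\pi^W(Y)\ge p_1/2$, and every $x\in Y$ has $\pi(J_j\mid x)=\Omega(1)$ for all $j$.

*Step 3: the root.* Let $j=1$ for the forward column placement and $j=10$ for the backward one. We have $\pi^W(Y\times J_j)\ge p_1\zeta/2$. So the columns $h\in J_j$ with $\pi^W(Y\mid h)\ge p_1\zeta/4$ have $\nu$-measure $\Omega(1)$. Each of them satisfies

$$\pi(Y\mid h)=\pi^W(Y\mid h)\,\pi(X''\mid h)\ge p_2:=p_0p_1\zeta/16.$$

The constant $p_2$ does not depend on $K$, so we can choose $K$ with $9K^{-\kappa}+1/K<p_2$. Then each such $h$ has ten typical intervals $I$ with $\pi(Y\cap I\mid h)\ge K^{-2}$. Fix intervals $I_1<\dots<I_{10}$ that work for a set of these columns of measure $\Omega(1)$.

Now label $\mathcal F$, starting with $h$ in this set. Choose its neighbors $x$ and $y$ in $Y$ and in their prescribed intervals. Since $x,y\in Y$, we can choose their neighbors $g$ and $g^\pm$ in the prescribed intervals. Choose $k$ independently in its interval. Since $g,k\in H''$ and each $I_i$ is typical, we can choose $y^\pm$ and $z$ as prescribed. Each choice succeeds with conditional probability $\Omega(1)$. ∎

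**Theorem 4.8.** *No exponent $\theta>1/2$ is feasible.*

*Proof.* Take four disjoint copies of $\mathcal F$, one for each pair of placements. With probability $\Omega(1)$, all four follow their placements, all nonadjacent pairs have $M>0$, and the rows and columns lie on the graphs of convex functions $a(t)$ and $b(s)$. Fix such a labeling.

Choose values of $s$ strictly between $J_2$ and $J_3$, between $J_5$ and $J_6$, and between $J_8$ and $J_9$. Let $\sigma_1\le\sigma_2\le\sigma_3$ be subgradients of $b$ at these values.

If $\sigma_3-\sigma_2\le\sigma_2-\sigma_1$, use the forward column placement. The line $hk$ has slope at most $\sigma_1$, and $g^-$ lies on or above it. All chords among $g^-,g,g^+$ have slopes in $[\sigma_2,\sigma_3]$. With $\ell=|s(g)-s(g^-)|$, we get

$$0\le\mathsf{sag}_b\le\ell(\sigma_3-\sigma_2)\le\ell(\sigma_2-\sigma_1)\le\mathsf{rise}_b.$$

Otherwise the backward placement gives $0\le\mathsf{sag}_b\le\mathsf{rise}_b$, by reflection.

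Having chosen the column placement, choose the row placement by the same rule. The corresponding copy of $\mathcal F$ also has $0\le\mathsf{sag}_a\le\mathsf{rise}_a$. This contradicts Lemma 4.6. ∎

### 4.4 Covers and the Query Algorithm

We obtain a cover by repeatedly extracting a subgraph of maximum normalized density, a device that goes back to Erdős and Simonovits [9].

**Lemma 4.9.** *For every $\varepsilon\in(0,1)$ there is a $\gamma>0$ with the following property. Any $N\ge2$ rows and columns have subsets $U_1,U_2,\dots$, called blocks, such that*

- *every conflict has both members in a common block;*
- *each $U_i$ spans at least $\gamma|U_i|^2$ conflicts;*
- $\sum_i|U_i|=O(N^{1+\varepsilon}\log N)$.

*Proof.* Let $E$ be the set of conflicts not yet covered, and let $e(U)$ count those inside $U$. Take as the next block a set $U$ maximizing $e(U)/|U|^{1+\varepsilon}$. Comparing with the set of all rows and columns gives $|U|\le N^{1+\varepsilon}e(U)/|E|$. The ratios $e(U)/|E|$ sum to $O(\log N)$ over all steps. It remains to prove the density bound.

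Let $\pi$ be uniform on the uncovered conflicts inside $U$. Let $\mu_0$ and $\nu_0$ give mass $1/|U|$ to each row and column of $U$. Consider nonempty sets $A$ of rows and $B$ of columns, and let $\alpha\le\beta$ be their two measures in sorted order. Split the larger set into at most $2\beta/\alpha$ parts, each no larger than the smaller set. Maximality gives

$$\pi(A\times B)\le(2\beta/\alpha)(2\alpha)^{1+\varepsilon}\le8\beta\alpha^\varepsilon.$$

The rows with marginal above $\Lambda/|U|$ have $\mu_0$-measure at most $1/\Lambda$. So they carry mass at most $8\Lambda^{-\varepsilon}$, and the same holds for columns. Delete both sets, with $\Lambda$ chosen so that mass $1/2$ remains. The remaining measure $\pi_0$ also satisfies $\pi_0(A\times B)\le\Lambda\alpha$. For $\theta=1/(2-\varepsilon)$, this gives

$$\pi_0(A\times B)\le(8\beta\alpha^\varepsilon)^\theta(\Lambda\alpha)^{1-\theta}=O\big((\alpha\beta)^\theta\big).$$

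If the conflict density of such blocks could be arbitrarily small, Lemma 4.1 would make $\theta>1/2$ feasible. This contradicts Theorem 4.8. ∎

The query algorithm applies Lemma 4.9 only to instances of constant size, where the greedy cover can be found by exhaustive search. Let $R$ be a large constant.

**Algorithm 3: Envelope queries on $N$ functions and points**

1. If $N$ is below a suitable constant, use brute force.
2. Compute a net $\mathcal N$ with parameter $R$. Triangulate the graph of $\max\mathcal N$ over a simplex containing the queries. Assign each query to a simplex whose projection contains it.
3. Put two functions in the same class if they pass strictly above the same vertices of the triangulation.
4. Split the queries of each simplex, and the functions of each class, into groups of size $\lceil N/r\rceil$, with at most one smaller group per simplex or class. The constant $r$ is defined below.
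5. For each query group, make a row for each of the four vertices of its simplex. For each function group, make a column from one of its functions. Compute the cover of Lemma 4.9.
6. For each block, recurse on all groups represented in it. For each query, return the best function among $\mathcal N$ and its recursive answers.

The triangulation has $R^{O(1)}$ simplices and vertices. The classes correspond to sign patterns of these vertices in the four-dimensional space of functions, so there are $R^{O(1)}$ classes. Let $R^c$ bound both the number of simplices and the number of classes, where $c$ is an absolute constant. Set $r=R^{c+1}$.

**Theorem 4.10.** *For every fixed $\varepsilon\in(0,1)$, a batch of envelope queries of size $N$ can be answered deterministically in $O(N^{1+\varepsilon})$ time.*

*Proof.* Suppose that a function exceeds $\max\mathcal N$ at a query point. Then it passes strictly above a vertex of that query's simplex. The corresponding row and column conflict, so the query and the function meet in a recursive call. This proves correctness.

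There are $O(r)$ rows and columns. By the net property, each row conflicts with at most $r/R+R^c=2r/R$ columns, so there are $O(r^2/R)$ conflicts. Use Lemma 4.9 with parameter $\varepsilon/(4c+4)$. Its density bound gives $|U_i|=O(r/\sqrt R)$. The subproblem sizes $N_i$ therefore satisfy

$$N_i=O(N/\sqrt R),\qquad\sum_iN_i=O(NR^{\varepsilon/4}\log R),$$

with constants that do not depend on $R$. For large $R$,

$$\sum_iN_i^{1+\varepsilon}=O(R^{-\varepsilon/4}\log R)\,N^{1+\varepsilon}\le\tfrac12N^{1+\varepsilon}.$$

The work outside the recursive calls is $O(N)$, and the time bound follows by induction. ∎

## 5 Conclusion

We showed that the relative neighborhood graph of an arbitrary point set in three dimensions can be constructed in $O(n^{1+\varepsilon})$ expected time, so the optimal exponent for the problem is $1$. Our proof gives no explicit bound on how the constant factor depends on $\varepsilon$. It remains open whether the time can be reduced to $O(n\operatorname{polylog}n)$, and whether the one randomized step, Lemma 2.1(b), can be avoided.

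## References

[1] P. K. Agarwal, H. Edelsbrunner, O. Schwarzkopf, and E. Welzl. Euclidean minimum spanning trees and bichromatic closest pairs. *Discrete Comput. Geom.* 6, 1991.

[2] P. K. Agarwal and J. Matoušek. Relative neighborhood graphs in three dimensions. *Comput. Geom.* 2, 1992.

[3] M. de Berg, O. Cheong, M. van Kreveld, and M. Overmars. *Computational Geometry: Algorithms and Applications.* Springer, 2008.

[4] K. Buchin et al. The $k$-hop relative neighborhood graph. arXiv:2612.07729, 2026.

[5] P. B. Callahan and S. R. Kosaraju. Faster algorithms for some geometric graph problems in higher dimensions. *SODA*, 1993.

[6] B. Chazelle and J. Friedman. A deterministic view of random sampling and its use in geometry. *Combinatorica* 10, 1990.

[7] K. Cheng, G. Mo, and H. Ding. Euclidean minimum spanning trees in three dimensions in near-linear time. arXiv:2612.39536, 2026.

[8] K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.* 4, 1989.

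[9] P. Erdős and M. Simonovits. Some extremal problems in graph theory. In *Combinatorial Theory and Its Applications I*, 1970.

[10] J. W. Jaromczyk and G. T. Toussaint. Relative neighborhood graphs and their relatives. *Proc. IEEE* 80, 1992.

[11] T. Kővári, V. T. Sós, and P. Turán. On a problem of K. Zarankiewicz. *Colloq. Math.* 3, 1954.

[12] M. Koyama, F. Mémoli, V. Robins, and K. Turner. Faster computation of degree-1 persistent homology using the reduced Vietoris–Rips filtration. Preprint, 2023.

[13] D. Krznaric, C. Levcopoulos, and B. J. Nilsson. Minimum spanning trees in $d$ dimensions. *ESA*, 1997.

[14] J. Matoušek. Reporting points in halfspaces. *Comput. Geom.* 2, 1992.

[15] J. Matoušek. Approximations and optimal geometric divide-and-conquer. *J. Comput. Syst. Sci.* 50, 1995.

[16] J. Ruppert and R. Seidel. Approximating the $d$-dimensional complete Euclidean graph. *CCCG*, 1991.

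[17] T.-H. Su and R.-C. Chang. On constructing the relative neighborhood graphs in Euclidean $k$-dimensional spaces. *Computing* 46, 1991.

[18] K. J. Supowit. The relative neighborhood graph, with an application to minimum spanning trees. *J. ACM* 30, 1983.

[19] G. T. Toussaint. The relative neighbourhood graph of a finite planar set. *Pattern Recognition* 12, 1980.
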